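\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\CLE}{\mathrm{CLE}}
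\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The resistance exponent of stable gaskets is not algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the effective resistance on Boltzmann planar maps with large faces
of index $\alpha\in(1,3/2)$. These maps are the quantum gravity counterparts
of the gaskets of the non-simple conformal loop ensembles $\CLE_{\kappa'}$,
with $\alpha=1/2+4/\kappa'$. Their distance exponent is $1/2$ for every
$\alpha$. We show that their resistance exponent is
\[
\frac12-\frac{\alpha-1}{3}
-\Big(\frac{2372}{27}-\frac{80\pi^2}{9}\Big)(\alpha-1)^2
+o\big((\alpha-1)^2\big)
\quad\text{as }\alpha\searrow1,
\]
whatever the choice of face weights. Since the last coefficient is
transcendental, the exponent satisfies no algebraic equation with algebraic
coefficients. In particular it is not given by a Coulomb gas formula,
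either directly or through the KPZ relation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parindent 0pt
\setlength{\parskip}{0.2cm plus1mm minus1mm}

\section{Introduction}

\subsection{Overview}

For $\kappa'\in(4,8)$, the gasket of a $\CLE_{\kappa'}$ carries a canonical
geodesic metric and a canonical resistance metric. Ambrosio, Miller and Yuan
\cite{AMY} proved that their approximations are tight, and Miller and Yuan
\cite{MYa,MYb} proved that the limits are unique. For $\kappa'=6$ they
describe the scaling limits of the chemical distance and of the random walk
on critical percolation clusters \cite{DMMY}. Each metric has a scaling
exponent, and these exponents are the main unknowns of the theory. The
construction places the resistance exponent $\alpha_{\mathrm r}$ between the
dimension of the double points of a loop and the dimension of its outer
boundary. For percolation this is the interval $[3/4,4/3]$, while
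simulations give $0.9826$ \cite{Gra}.

A successful way to compute planar exponents has been to solve the problem
on a random planar map and to return to the plane with the KPZ relation.
The random map version of the $\CLE_{\kappa'}$ gasket is the \emph{planar
map with large faces} of index $\alpha=1/2+4/\kappa'$, whose scaling limit
is the \emph{stable gasket} \cite{LGM,CMR}. On these maps the problem for
distances does have an exact solution: a face of degree $\ell$ has diameter
of order $\ell^{1/2}$. It is natural to hope that the resistance exponent
is also a simple function of $\alpha$, as are the exponents for the volume,
the cut edges and the outer boundaries.

The goal of this paper is to show that it is not. We compute the resistance
exponent of these maps to second order at $\alpha=1$, which corresponds to
$\kappa'=8$, and we find a transcendental coefficient.

Our results concern the random maps, and they are asymptotic in $\alpha$.
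We do not determine the Euclidean exponent $\alpha_{\mathrm r}$, and we do
not settle the Alexander--Orbach conjecture in the plane, which was our
original aim. Section~\ref{se:other} explains what is missing.

\subsection{Planar maps with large faces}

All maps are finite, planar, rooted and bipartite. The face to the right of
the root edge is the \emph{boundary}, and its degree is the
\emph{perimeter}. Given $\q=(q_k)_{k\ge1}$ with $q_k\ge0$, the
\emph{$\q$-weight} of a map is the product of $q_{\deg(f)/2}$ over its other
faces $f$. Let $W^{(\ell)}$ be the total $\q$-weight of the maps of
perimeter $2\ell$, with $W^{(0)}=1$. Dividing by $W^{(\ell)}$ gives the law
of the \emph{Boltzmann map of perimeter $2\ell$}.

\begin{definition}\label{def:type}
Let $\alpha\in(1,3/2)$. We say that $\q$ has \emph{index $\alpha$} if all
$W^{(\ell)}$ are finite and there are $p_\q,c_\q>0$ such that
\[
q_k\sim p_\q\sin(\pi(\alpha-1))\,c_\q^{1-k}k^{-\alpha-1/2},
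\qquad
W^{(\ell)}\sim\tfrac12p_\q\,c_\q^{\ell+1}\ell^{-\alpha-1/2}.
\]
\end{definition}

These asymptotics hold for the non-generic critical weight sequences of
\cite{LGM,BBG} in the dense phase; see \cite[Section~2.1]{BC}. Such
sequences exist for every $\alpha$. They arise in particular as gaskets of
the dense $O(n)$ model with $n=2\sin(\pi(\alpha-1))$.

We give each edge unit resistance and write $\CR(x,y)$ for the effective
resistance. In the Boltzmann map of perimeter $2\ell$, let $\CR_\ell$ be the
resistance between the root vertex and the vertex reached after $u$ steps
along the boundary, where $u$ is uniform in $\{0,\dots,2\ell\}$. Counting cut
edges gives the lower bound $3/2-\alpha$ for the growth exponent of
$\CR_\ell$, and comparing with distances gives the upper bound $1/2$.

\subsection{Main results}

Let
\[
\Fa=\frac{2372}{27}-\frac{80\pi^2}{9}=0.1220\ldots
\]

\begin{theorem}\label{th:main}
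There are $\eps_0>0$ and a function $\omega$ with $\omega(\eps)\to0$ as
$\eps\searrow0$ such that the following holds. If $\q$ has index $1+\eps$
with $\eps<\eps_0$, then
\[
\lim_{\ell\to\infty}\p\left[\,\left|\frac{\log\CR_\ell}{\log\ell}
-\Big(\frac12-\frac\eps3-\Fa\eps^2\Big)\right|
\le\eps^2\omega(\eps)\right]=1 .
\]
\end{theorem}

We neither assume nor prove that $\log\CR_\ell/\log\ell$ converges. Call
$\rho$ a \emph{resistance exponent at $\alpha$} if it is a subsequential
limit in probability of this ratio for some $\q$ of index $\alpha$.

\begin{corollary}\label{co:alg}
Let $\alpha_j\searrow1$ and let $\rho_j$ be a resistance exponent at
$\alpha_j$. There is no non-zero polynomial $P$ with algebraic coefficients
such that $P(\alpha_j,\rho_j)=0$ for every $j$.
\end{corollary}

The conclusion is unchanged if we replace $\alpha$ by $\kappa'$, or $\rho$
by its image $(1+\kappa'/4)\rho-\kappa'\rho^2/8$ under the KPZ relation. It
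therefore excludes every formula of Coulomb gas type. It does not exclude a
transcendental equation, such as the one for the backbone exponent in
\cite{NQSZ}.

\subsection{Relationship with other work}\label{se:other}

\subsubsection{Random walks on maps with large faces}
Curien and Marzouk \cite{CM} proved that the random walk on the infinite
maps is subdiffusive. Archer \cite{Arc} constructed the Brownian motion on
stable looptrees, where resistance and distance are comparable. We are not
aware of earlier sharp asymptotics for the resistance exponent of stable
gaskets. The decomposition of a map into pieces with simple boundary, on
which our proof rests, is taken from Curien and Kortchemski \cite{CK} and
Richier \cite{Ric}.

\subsubsection{Expansions in the dimension}
Theorem~\ref{th:main} is an analogue of the non-rigorous expansion of the
conductivity exponent of percolation in $6-d$, due to Harris, Kim and
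Lubensky \cite{HKL} at first order. Stenull, Janssen and Oerding \cite{SJO}
rederived the second order term by reading Feynman diagrams as resistor
networks. That point of view guided our computation. Here the first order
term comes from a cycle, and the second from a cycle with a chord.

\subsubsection{The Alexander--Orbach conjecture}
This conjecture \cite{AO} states that the incipient infinite cluster has
spectral dimension $4/3$. It holds in high dimensions \cite{KN}. In the
plane it is equivalent to $\alpha_{\mathrm r}=91/96$ at $\kappa'=6$
\cite{DMMY}, and it is expected to be false. The following is heuristic.
The concavity of the resistance in the edge resistances suggests that
$\alpha_{\mathrm r}$ is at least the KPZ image of $\rho$. The conjecture
would then fail if $\rho>0.4363$ at $\alpha=7/6$, and the three terms in
Theorem~\ref{th:main} add up to $0.4411$ there. We prove neither the
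comparison nor a bound on the remainder at $\alpha=7/6$.

\subsection{Proof strategy and outline}

Two boundary vertices are joined by a chain of independent \emph{beads},
which are maps with simple boundary, and $\CR_\ell$ is the sum of their
resistances. We study the mean resistance $M(N)$ contributed by the beads of
perimeter at most $N$. When $\alpha$ is close to $1$, a large bead usually
has a \emph{central face} which touches its boundary all the way around.
Seen from this face, the bead is a necklace of smaller beads, and nearly all
of these are much smaller. Their resistances obey a law of large numbers,
so the bead looks like a cycle whose resistance per unit length is
determined by $M(N)$. This gives a differential equation for $M$, and hence
the first order term. At the next order the necklace contains one bead of
comparable size, which is itself close to a cycle.

The main difficulty is that the beads without a central face could a priori
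carry most of the resistance. We rule this out with a fourth moment bound
which is uniform as $\alpha\searrow1$, and by showing that the probability
of having no central face vanishes at first order.

Section~\ref{se:prelim} contains the decompositions and the renewal
estimates. The moment bound is proved in Section~\ref{se:apriori} and the
differential equation in Section~\ref{se:expansion}. We deduce the main
results in Section~\ref{se:proof}. Appendix~\ref{app} evaluates two
integrals.

\subsection*{Notation}
Throughout,
\[
\eps=\alpha-1,\qquad s=\alpha-\tfrac12,\qquad\delta=2-1/s,
\qquad\text{so that}\quad s\delta=2\eps .
\]
We assume that $\delta$ is smaller than an absolute constant. The constants
$C,c>0$ and those implicit in $\asymp$ are absolute, whereas $C_\q$ may
depend on $\q$. We write $o_N(1)$ for a term which tends to $0$ as
$N\to\infty$ with $\q$ fixed. A quantity is $O(\delta^k)$ if the limit
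superior of its absolute value as $N\to\infty$ is at most $C\delta^k$. It is
$o(\delta^k)$ if this limit superior is at most $\delta^k$ times a function
of $\delta$ alone which tends to $0$. To prove a bound of the latter kind, it
suffices to consider sequences of pairs $(\q,N)$ in which $\delta\to0$ and
$N$ is as large as we like in terms of $\q$. In
Section~\ref{se:expansion}, ``as $\delta\to0$'' refers to such a sequence.

\section{Preliminaries}\label{se:prelim}

This section collects the exact identities on which the proof is based
(Sections~\ref{se:beads} and~\ref{se:necklaces}) and some consequences of
regular variation (Section~\ref{se:renewal}).

\subsection{Beads and chains}\label{se:beads}

Let $\CW(z)=\sum_\ell W^{(\ell)}z^{2\ell}$, $z_c=c_\q^{-1/2}$,
$\CW_c=\CW(z_c)<\infty$ and $y_c=z_c\CW_c$. Let $\xi$ have law
$\p[\xi=2\ell]=W^{(\ell)}c_\q^{-\ell}/\CW_c$, and let $\Xi_L$ be a sum of $L$
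independent copies of $\xi$. Then, as $\mu\searrow0$,
\begin{equation}\label{eq:xi}
1-\E[e^{-\mu\xi/2}]\sim A_\q\mu^s,
\qquad A_\q=\frac{p_\q c_\q\Gamma(1-s)}{2s\CW_c}.
\end{equation}

A \emph{blob} is either a map whose boundary is a simple cycle, or the map
with a single edge. The \emph{weight} of a blob of perimeter $P$ is $y_c^P$
times its $\q$-weight, and $B_P$ is the total weight of these blobs. A
\emph{bead} is a blob together with a boundary vertex $x_+$ different from
the root vertex $x_-$. The two vertices cut the boundary into the
\emph{outer arc}, which starts with the root edge and has $l$ edges, and the
\emph{inner arc}, which has $m$ edges. We write
\[
t=l+m,\qquad r=\CR(x_-,x_+)\le l\wedge m .
\]
A \emph{chain} is obtained from a sequence of beads by gluing the vertex
$x_+$ of each to the vertex $x_-$ of the next.

Take a map of perimeter $2\ell$ and $u\in\{0,\dots,2\ell\}$, and cut at the
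boundary cut vertices between the root corner and the $u$th corner. This
writes the map uniquely as a chain of $n\ge0$ beads, with an arbitrary map
grafted in each of the $t_1+\dots+t_n+2$ corners along its two sides
(cf.\ \cite{CK,Ric}). Hence
\begin{equation}\label{eq:gf}
\sum_\ell(2\ell+1)W^{(\ell)}z^{2\ell}
=\CW(z)^2\sum_{n\ge0}
\Big(\sum_P(P-1)B_P\big(z\CW(z)/y_c\big)^P\Big)^n .
\end{equation}

\begin{lemma}\label{le:tail}
The weights of the beads form a probability measure $\p$, and
\[
\p[t>x]\sim\frac{b\,x^{\delta-1}}{1-\delta},
\qquad b=\frac{(1-\delta)\CW_cA_\q^{-1/s}}{2s\Gamma(\delta)} .
\]
\end{lemma}

\begin{proof}
Put $z=z_ce^{-\mu/2}$ and $z\CW(z)=y_ce^{-\lambda}$, so that
$\lambda\sim A_\q\mu^s$ by \eqref{eq:xi}. The left side of \eqref{eq:gf} is
finite and asymptotic to $2s\CW_cA_\q\mu^{s-1}$. Therefore
\[
1-\sum_P(P-1)B_Pe^{-\lambda P}\sim
\frac{\CW_cA_\q^{-1/s}}{2s}\,\lambda^{1-\delta}.
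\]
This gives the first claim. The second follows from Karamata's Tauberian
theorem \cite[Corollary~8.1.7]{BGT}.
\end{proof}

Given the unrooted blob, $(x_-,x_+)$ is a uniform pair of distinct boundary
vertices. In particular $l$ is uniform in $\{1,\dots,t-1\}$ given $t$, and
$(l,m,r)$ has the same law as $(m,l,r)$. The single edge has probability
$p_1=y_c^2$. We let $\Fb_1,\Fb_2,\dots$ be independent beads and set
$S_n=l_1+\dots+l_n$ and $T_n=m_1+\dots+m_n$. We write
$(\wt S_n,\wt T_n)$ for an independent copy of these sums.

\subsection{Necklaces}\label{se:necklaces}

A \emph{necklace} is a chain whose two ends are glued together. Consider a
blob and an inner face $f$ which shares an edge with the boundary. Removing
this edge leaves a chain with maps grafted only on the side of $f$. So the
blob is a necklace around $f$, whose outer arcs form the boundary, with a
map grafted in each corner along the inner arcs. The edges shared by $f$ and
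the boundary are the beads which consist of a single edge. The grafted maps
do not affect resistances between boundary vertices, and we sum over them.
If the inner arcs have total length $L$, the face and the grafted maps
contribute the factor
\[
w(L)=y_c^{-L}\sum_jq_{(L+j)/2}\,[z^j]\CW(z)^L
=\E\big[q_Kc_\q^K\big],\qquad K=\tfrac12(L+\Xi_L),
\]
for even $L$. We set $w(L)=0$ for odd $L$.

\begin{lemma}\label{le:necklace}
Let $F\ge0$ be a function of a necklace.
\begin{enumerate}[(i)]
\item\label{it:root} Let $f$ be the face at the root edge. The weighted sum
of $F$ over all blobs other than the single edge is
\[
\sum_{n\ge2}\E\big[w(T_n)F(\Fb_1,\dots,\Fb_n);\ \Fb_1\text{ is the single
edge}\big].
\]
\item\label{it:faces} Suppose that $F$ is invariant under cyclic shifts. The
weighted sum of $F$ over all blobs, and all inner faces $f$ which share an
edge with the boundary, is
\[
\sum_{n\ge2}\frac1n\,\E\big[S_nw(T_n)F(\Fb_1,\dots,\Fb_n);\ \text{some
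$\Fb_i$ is the single edge}\big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part \eqref{it:root} is the decomposition above. For \eqref{it:faces}, let
$G$ be the number of single edges in the necklace, and apply
\eqref{it:root} to $S_nF/G$. After averaging over the root, each face is the
face at the root edge with probability $G/S_n$. After averaging over cyclic
shifts, $\Fb_1$ is the single edge with probability $G/n$.
\end{proof}

\begin{lemma}\label{le:w}
Along even $L$ we have $w(L)\sim2gL^{\delta-3}$, where
\[
\frac gb=\frac{\sin(\pi s\delta)}{s\sin(\pi\delta)}=1+O(\delta^2).
\]
\end{lemma}

\begin{proof}
We have $w(L)\sim p_\q c_\q\sin(\pi\eps)\,\E[K^{-1-s}]$. Write $K^{-1-s}$ as
$\Gamma(1+s)^{-1}\int_0^\infty\mu^se^{-\mu K}d\mu$, and note that
$(1+s)/s=3-\delta$. By \eqref{eq:xi} and dominated convergence,
\[
\E[K^{-1-s}]\sim(A_\q L)^{\delta-3}\,\frac{\Gamma(4-\delta)}{\Gamma(2+s)} .
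\]
Hence
\[
\frac gb=\frac{2s^2\sin(\pi\eps)\,\Gamma(\delta)\Gamma(4-\delta)}
{(1-\delta)\,\Gamma(1-s)\Gamma(2+s)} .
\]
The reflection formula turns this into
$2\sin(\pi\eps)\sin(\pi s)/(s\sin(\pi\delta))$, and
$\sin(\pi s)=\cos(\pi\eps)$.
\end{proof}

\subsection{Renewal estimates}\label{se:renewal}

Fix a smooth function $\phi$ with $\phi=1$ on $[0,1/2]$, $\phi=0$ on
$[1,\infty)$ and $\phi'<0$ in between. Let $\psi(x)=-x\phi'(x)$, so that
$\int\psi(x)\,dx/x=1$. Define
\begin{equation}\label{eq:M}
\Lambda(N)=\E[l\,\phi(t/N)],\qquad M(N)=\E[r\,\phi(t/N)],\qquad
\theta_N=\frac{M(N)}{\Lambda(N)} .
\end{equation}
Thus $\theta_N$ is the mean resistance per unit length at scale $N$. For
$N\ge4$ we have $p_1/\Lambda(N)\le\theta_N\le1$. By Lemma~\ref{le:tail},
\begin{equation}\label{eq:Lambda}
\Lambda(N)\sim\frac{bN^\delta}{2\delta}\int\psi(x)x^{\delta-1}dx,
\qquad\frac{N\Lambda'(N)}{\Lambda(N)}\to\delta .
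\end{equation}
Let $U(x)=\sum_{j\ge0}\p[T_j\le x]$.

\begin{lemma}\label{le:renewal}
There is $x_0=x_0(\q)$ such that the following hold for $x_0\le x\le y$,
integers $k\ge x_0$, even $L\ge x_0$, and $p\le4$.
\begin{gather}
\p[t>x]\le C\delta\frac{\Lambda(x)}x,\quad
\p[l=k]\le C\delta\frac{\Lambda(k)}{k^2},\quad
w(L)\asymp\delta\frac{\Lambda(L)}{L^3},\quad
\theta_x\le2\theta_y\Big(\frac yx\Big)^{\delta},\label{eq:r1}\\
\E[l;m\le x]\le C\Lambda(x),\qquad
\E[l^{3/2};m\le x]\le C\Lambda(x)\sqrt x,\label{eq:r2}\\
U(x)\asymp\frac x{\Lambda(x)},\qquad
\sum_{j\ge0}\binom{j+p}p\p[T_j\le x]\le U(x)^{p+1},\label{eq:r3}\\
\sum_{j\ge0}\E[S_j;T_j\le x]\le CxU(x).\label{eq:r4}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:r1} follow from Lemmas~\ref{le:tail} and~\ref{le:w} and
\eqref{eq:Lambda}, since $\p[l=k]=\sum_{P>k}B_P$ decreases in $k$ and $M$
increases. For \eqref{eq:r2}, use $\p[m\le x\mid t]\le x/(t-1)$ when $t>x$.
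By Wald's identity, $U(x)\,\E[m\wedge x]\in[x,2x]$, and
$\E[m\wedge x]\asymp\Lambda(x)$. The binomial coefficient counts the ways of
cutting $j$ beads into $p+1$ consecutive blocks. The blocks are independent,
and if $T_j\le x$ then each has inner length at most $x$. This proves
\eqref{eq:r3}. Finally, $\E[S_j;T_j\le x]\le j\,\E[l;m\le x]\,\p[T_{j-1}\le x]$,
which gives \eqref{eq:r4}.
\end{proof}

\section{A priori estimates}\label{se:apriori}

In this section we bound the fourth moment of the resistance of a bead in
terms of the unknown quantity $\theta_N$. It is essential that the constant
does not depend on $\q$. Let $V(N)=\E[r^4;l\le N]$.

\begin{proposition}\label{pr:moment}
For all $N$ large enough in terms of $\q$,
\[
V(N)\le C\delta\,\Lambda(N)\,\theta_N^4N^3 .
\]
\end{proposition}

We cover the outer arc of a bead by chains (Section~\ref{se:explore}) and
control the resulting sum with a superharmonic function
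(Section~\ref{se:super}). The moments of a chain are in turn bounded by
those of its beads. The loop closes because beads of a given scale are rare
(Section~\ref{se:momentproof}).

\subsection{Exploring the outer arc}\label{se:explore}

Let $\Fb$ be a bead other than the single edge, and view it as a necklace
around the face at its root edge. The \emph{first segment} of $\Fb$ is the
chain formed by the root edge and those of the following beads whose outer
arcs lie entirely in the outer arc of $\Fb$. If the first segment ends at
$x_+$, we stop. Otherwise $x_+$ lies in the interior of the outer arc of the
next bead of the necklace. We move the second marked vertex of that bead to
$x_+$, call the result $\Fb'$, and repeat with $\Fb'$. The single edge is
its own first segment.

This produces segments with resistances $\rho_1,\rho_2,\dots$ and outer
lengths $u_1,u_2,\dots$, where $\rho_i\le u_i$ and $\sum u_i=l$. By Rayleigh
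monotonicity and the triangle inequality, $r\le\sum\rho_i$. H\"older's
inequality then gives
\begin{equation}\label{eq:holder}
r^4\le l^3\,\Sigma,\qquad\text{where}\quad
\Sigma=\sum_i\rho_i^4u_i^{-3}\le l .
\end{equation}

For a function $h\ge0$ on the positive integers, define
\[
(\mathcal Kh)(m)=p_1\sum_{i=1}^{m-1}\sum_{j,k\ge0}
\E\big[w(1+T_j+i+\wt T_k)\,h(m-i+\wt S_k)\big].
\]
By Lemma~\ref{le:necklace}\eqref{it:root}, for every $G\ge0$,
\begin{equation}\label{eq:K}
\E[h(m)G(\Fb');\ \Fb'\text{ exists}]=\E[(\mathcal Kh)(m)\,G(\Fb)].
\end{equation}
Here $j$ and $k$ count the beads of the necklace between the root edge and
$\Fb'$ and after $\Fb'$. The index $i$ is the length of the inner arc of
$\Fb'$ before its marked vertex was moved.

\subsection{A superharmonic function}\label{se:super}

\begin{lemma}\label{le:super}
There is $N_0=N_0(\q)\ge x_0$ such that $h(m)=\sqrt{m+N_0}$ satisfies
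\[
h(m)-(\mathcal Kh)(m)\ge\frac{c\,p_1h(m)}{\Lambda(m+N_0)}
\qquad\text{for all }m\ge1 .
\]
\end{lemma}

\begin{proof}
Write $\ol m=m+N_0$ and $z_i=p_1\sum_{j,k}\E[w(1+T_j+i+\wt T_k)]$.

\textbf{Step 1.} We claim that $\sum_{i\ge1}z_i\le1$. Apply \eqref{eq:K} with
$G=1$ to the indicator of $[N,\infty)$. For each $a$ this gives
$\p[m\ge N]\ge(z_1+\dots+z_a)\,\p[m\ge N+a]$. The ratio of the two
probabilities tends to $1$ as $N\to\infty$, by regular variation.

\textbf{Step 2.} We bound the missing mass $\sum_{i\ge m}z_i$ from below. Let
$x$ range over $\ol m,2\ol m,4\ol m,\dots$ By Lemma~\ref{le:w},
\[
\sum_{i\ge\ol m}w(1+T_j+i+\wt T_k)\ge
c\,b\sum_xx^{\delta-2}\,\one\{T_j\le x,\ \wt T_k\le x\}.
\]
Together with \eqref{eq:Lambda} and \eqref{eq:r3}, this gives
\[
\sum_{i\ge m}z_i\ge c\,p_1b\sum_xx^{\delta-2}U(x)^2
\ge c\,p_1\delta\sum_x\frac1{\Lambda(x)}\ge\frac{c\,p_1}{\Lambda(\ol m)} .
\]
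In the last step, the geometric series produces a factor of order
$1/\delta$.

\textbf{Step 3.} We have $h(m-i+y)\le h(m)+\vartheta(y)$, where
$\vartheta(y)=\min(y/\sqrt{\ol m},\sqrt y)$ is concave. By Jensen's
inequality and \eqref{eq:r4},
$\sum_k\E[\vartheta(\wt S_k);\wt T_k\le x]\le CU(x)\vartheta(x)$. Split the
sum defining $\mathcal K$ according to the dyadic interval $(x/2,x]$ that
contains the argument of $w$. The term $\vartheta(\wt S_k)$ then contributes
at most
\[
\frac{C_\q}{\sqrt{\ol m}}
+Cp_1\sum_{x\ge x_0}\frac{\delta\Lambda(x)}{x^3}\,(\ol m\wedge x)\,
U(x)^2\vartheta(x)
\le\frac{C_\q}{\sqrt{\ol m}}+\frac{Cp_1\delta\sqrt{\ol m}}{\Lambda(\ol m)} .
\]
The constant $C_\q$ comes from $x\le2x_0$ and does not depend on $N_0$. For
$N_0$ large, the first term is smaller than the second. By Steps~1 and~2,
$\mathcal Kh\le h-(c-C\delta)p_1h/\Lambda(\ol m)$, and $\delta$ is small.
\end{proof}

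\subsection{Proof of the moment bound}\label{se:momentproof}

Let
\[
A(N)=\frac{V(N)}{\Lambda(N)\theta_N^4N^3},\qquad
H(y)=\sum_{j\ge0}\E\big[(1+r_1+\dots+r_j)^4;\ S_j\le y\big].
\]
By symmetry, $H(y)$ does not change if $S_j$ is replaced by $T_j$.

\begin{lemma}\label{le:H}
For $y$ large in terms of $\q$, we have
$H(y)\le CU(y)(\theta_yy)^4(1+A(y))$.
\end{lemma}

\begin{proof}
Let $v_k=U(y)\,\E[r^k;l\le y]$. Expand the fourth power. In a monomial which
involves $p$ distinct beads, replace $\{S_j\le y\}$ by the event that each
of these beads has $l\le y$ and that the other $j-p$ beads have total outer
length at most $y$. By \eqref{eq:r3}, $H(y)$ is at most $CU(y)$ times a sum
of products $v_{k_1}\cdots v_{k_p}$ with $k_1+\dots+k_p\le4$. H\"older's
inequality gives $v_k\le\max(v_1,v_4^{1/4})^k$. Now
$v_4\le C(\theta_yy)^4A(y)$, and
\[
v_1\le U(y)\Big(M(y)+V(y)^{1/4}\,\p[t>y/2]^{3/4}\Big)
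\le C\theta_yy\,\big(1+A(y)^{1/4}\big).
\]
Since $\theta_yy\ge1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:moment}]
Let $h$ be as in Lemma~\ref{le:super}. We have
$\Sigma(\Fb)=\rho_1^4u_1^{-3}+\Sigma(\Fb')$, and the outer arc of $\Fb'$ is
shorter than that of $\Fb$. Also $\E[h(m)\Sigma;l\le N]<\infty$. Hence
\eqref{eq:K} gives
\[
\E[(h-\mathcal Kh)(m)\,\Sigma;\ l\le N]\le\Pi,\qquad
\Pi=\E[h(m)\rho_1^4u_1^{-3};\ l\le N].
\]
By symmetry, $\E[r^4;m\le N/4]=V(N/4)$. So \eqref{eq:holder} and
Lemma~\ref{le:super} yield
\begin{equation}\label{eq:V}
V(N)\le V(N/4)+Cp_1^{-1}\Lambda(N)N^{5/2}\,\Pi .
\end{equation}

We compute $\Pi$ with Lemma~\ref{le:necklace}\eqref{it:root}. Suppose that
the first segment consists of the root edge and $j$ beads. If the next bead
has lengths $(l,m)$, there are $l$ possible positions for $x_+$. Therefore
\[
\Pi\le C_\q+p_1\sum_{j\ge0}\E\left[\frac{(1+r_1+\dots+r_j)^4}{(1+S_j)^3}\,
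Z(T_j);\ 1+S_j\le N\right],
\]
where
\[
Z(y)=\sum_{k\ge0}\E\big[l\,h(l+\wt S_k)\,w(1+y+m+\wt T_k)\big].
\]
Below, $x$ and $y$ range over the numbers $2^iN$ with $i$ an integer. Split
$Z$ according to the argument of $w$, and use
\eqref{eq:r1}--\eqref{eq:r4}. This gives
\[
Z(T_j)\le C_\q\one\{T_j\le2N_0\}
+C\delta\sum_{x\ge T_j\vee N_0}\Lambda(x)x^{-3/2}.
\]
The first term contributes at most $C_\q$ to $\Pi$, by \eqref{eq:r4}. For
the second, we split according to $1+S_j\in(y/2,y]$. On
$\{S_j\le y,\,T_j\le x\}$, the sum over $j$ of the fourth powers has
expectation at most $H(x\wedge y)$. Summing over the larger of $x$ and $y$
and applying Lemma~\ref{le:H}, we obtain
\[
\Pi\le C_\q+Cp_1\delta\sum_{N_0\le y\le N}\Lambda(y)y^{-9/2}H(y)
\le C_\q+Cp_1\delta\sum_{N_0\le y\le N}\sqrt y\,\theta_y^4\,(1+A(y)).
\]
We insert this into \eqref{eq:V} and divide by $\Lambda(N)\theta_N^4N^3$.
Using $\theta_y\le2\theta_N(N/y)^\delta$ and $\theta_N\ge p_1/\Lambda(N)$, we
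get
\[
A(N)\le\tfrac12A(N/4)
+C\delta\sum_{i\ge0:\,2^{-i}N\ge N_0}2^{-i/4}\big(1+A(2^{-i}N)\big)+o_N(1).
\]
The function $A$ is locally bounded. For small $\delta$, the inequality
shows first that $A$ is bounded, and then that $\limsup A\le C\delta$.
\end{proof}

One consequence is that $\theta_N$ varies slowly. By H\"older's inequality,
\[
M(N)-M(N/2)\le V(N)^{1/4}\,\p[t>N/4]^{3/4}\le C\delta M(N).
\]
Hence, for each fixed $x>0$,
\begin{equation}\label{eq:slow}
\theta_{xN}/\theta_N=1+o(1).
\end{equation}

\section{The expansion at one scale}\label{se:expansion}

This section is devoted to the differential equation for $M$. Let
\[
\sB=\frac{593}{36}-\frac{5\pi^2}3=0.02288\ldots
\]

\begin{proposition}\label{pr:ode}
We have
\[
\frac{NM'(N)}{M(N)}=\frac\delta3-\frac23\,\sB\,\delta^2+o(\delta^2).
\]
\end{proposition}

We reformulate the statement in Section~\ref{se:setup}. In
Section~\ref{se:central} we show that a central face exists with high
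probability, and in Section~\ref{se:cycle} we deduce that beads are close to
cycles. Section~\ref{se:order} contains an exact formula for the mean
resistance of a necklace, and the proof is completed in
Section~\ref{se:odeproof}.

\subsection{Setup}\label{se:setup}

For a blob of perimeter $P$, let $Q$ be the average of $\CR(x,y)$ over the
$P^2$ pairs of boundary vertices. For a cycle, $Q$ is approximately $P/6$.
Define
\[
X=\frac Q{\theta_NN}-\frac P{6N},\qquad
J(F)=\frac{N^{1-\delta}}b\sum_PPB_P\,\psi(P/N)\,\E_P[F],
\]
where $\E_P$ is the expectation for the Boltzmann blob of perimeter $P$. By
Lemma~\ref{le:tail}, $J(1)=\int\psi(x)x^{\delta-2}dx+o_N(1)$ and
$J(P/N)=1+O(\delta)$. Differentiating \eqref{eq:M} gives
\[
NM'(N)=\sum_PPB_P\,\psi(P/N)\,\E_P[Q],\qquad
N\Lambda'(N)=\sum_P\tfrac12P(P-1)B_P\,\psi(P/N).
\]
By \eqref{eq:Lambda}, it follows that
\[
\frac{NM'(N)}{M(N)}=\delta\Big(\frac13+\frac{2J(X)}{J(P/N)}\Big)+o_N(1).
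\]
So Proposition~\ref{pr:ode} is equivalent to
\begin{equation}\label{eq:goal}
J(X)=-\tfrac13\sB\,\delta+o(\delta).
\end{equation}
Since $\E_P[Q^4]\le\E[r^4\mid t=P]$, Proposition~\ref{pr:moment} gives
\begin{equation}\label{eq:X4}
J(X^4)=O(1).
\end{equation}

For the rest of this section we measure lengths in units of $N$ and
resistances in units of $\theta_NN$. We write $\int dx$ for $N^{-1}$ times
the sum over the vertices $x\ne x_+$ of the outer arc of a bead. Let
$\nu=(N/\Lambda(N))\,\p$. By \eqref{eq:M} and the symmetry of beads,
\begin{equation}\label{eq:centred}
\nu[l\phi(t)]=\nu[m\phi(t)]=\nu[r\phi(t)]=1 .
\end{equation}
As $N\to\infty$, the law of $(l,m)$ under $\nu$ converges away from the
origin to
\begin{equation}\label{eq:nu}
2\delta\,c_\delta\,t^{\delta-3}\,dl\,dm,\qquad c_\delta=1+O(\delta).
\end{equation}
By \eqref{eq:r1}, for $x\ge1/8$ and $y\ge1/N$,
\begin{equation}\label{eq:density}
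\nu[x\le l\le x+y]\le C\delta y .
\end{equation}
For a bead with $l\le1$, set $\ol t=t\wedge1$ and
$\varrho^4=r^4+\ol t^{\,-1}\int\CR(x_-,x)^4dx$. Then $r\le\varrho$ and
$\int\CR(x_-,x)\,dx\le\ol t\varrho$.

\begin{lemma}\label{le:bead}
We have $\nu[\varrho^4;l\le1]=O(\delta)$. For each $a\in(0,1]$,
\[
\nu\big[(\ol t+\varrho)^2;\ l\le1,\ t\notin(a,1/a)\big]
\le C\delta a^{1/4}+o_N(1).
\]
\end{lemma}

\begin{proof}
Moving $x_+$ to another vertex of the outer arc gives a bead of the same
weight. So Proposition~\ref{pr:moment} and \eqref{eq:r1} show that
$\nu[\varrho^4;\,l\le1,\,t>1]\le C\delta$, and that
\[
\nu[\varrho^4;\ y/2<t\le y]\le C\delta y^{3-4\delta}
\qquad\text{for }C_\q/N\le y\le1 .
\]
Moreover $\nu[t>y/2]\le C\delta y^{\delta-1}$ for all $y\ge C_\q/N$. Apply
the Cauchy--Schwarz inequality on each dyadic interval below $a$, and on
$\{t\ge1/a\}$. The beads with $t\le C_\q/N$ contribute at most
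$C_\q/(\theta_N^2N)=o_N(1)$.
\end{proof}

We will consider necklaces of $n$ independent beads with
\[
\tau=n\Lambda(N)/N\in[1/8,2],
\]
so that $n\,\E=\tau\nu$. Write $S$, $T$ and $R$ for the sums of the $l_i$,
the $m_i$ and the $r_i$. With probability $1-O(\delta)$, every $t_i$ is at
most $1/2$. By \eqref{eq:centred} and Lemma~\ref{le:bead}, it follows that
\begin{equation}\label{eq:lln}
\E\big[|(S,T,R)-(\tau,\tau,\tau)|\wedge1\big]=O(\sqrt\delta),
\qquad\E[R^2;S\le1]=O(1).
\end{equation}
We apply $e^{-x}\le1-x+x^2/2$ to the variables $r_i\phi(t_i)\ge0$, whose sum
has mean $\tau$ and whose second moments add up to $O(\delta)$. This gives
\begin{equation}\label{eq:lower}
\p[R<1/20]\le e^{-c/\delta}.
\end{equation}
These bounds remain true if one bead is left out.

\subsection{The central face}\label{se:central}

An inner face of a blob is \emph{central} if it shares an edge with the
boundary and every bead of its necklace has $l_i<S/2$. A blob has at most
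one central face. Indeed, any other face which shares an edge with the
boundary lies in one bead $\Fb_i$, so its own necklace contains a bead of
outer length at least $S-l_i>S/2$.

Fix a smooth $\zeta$ with values in $[0,1]$, equal to $0$ on $[0,1/16]$ and
to $1$ on $[1/8,\infty)$. If a blob has a central face whose necklace has
$\tau\in[1/8,2]$, let $\chi=\zeta(T)$. Otherwise let $\chi=0$. Set
\[
\Psi(S,T)=S^2\,T^{\delta-3}\,\psi(S)\,\zeta(T),\qquad
I=\one\{\max_il_i<S/2\}.
\]
The function $\Psi$ and its derivatives are bounded. We write $\Psi_0$ for
the same function with $\delta=0$, and $\sum'$ for the sum over those $n$
for which $\tau\in[1/8,2]$.

\begin{lemma}\label{le:transfer}
For $F=1$ and for $F=X$,
\[
J(\chi F)=\frac gb\sum\nolimits'\frac1n\,\E[\Psi(S,T)\,I\,F]+o_N(1).
\]
For every function $F\ge0$ of the necklace which is invariant under cyclic
shifts, $J(\chi F)\le C\sum'n^{-1}\E[F;\,1/2\le S\le1]$.
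\end{lemma}

\begin{proof}
By Lemmas~\ref{le:necklace}\eqref{it:faces} and~\ref{le:w}, the formula holds
if we insert three more factors in the expectation. These are a factor
$1+o_N(1)$, the indicator that some bead is a single edge, and
$1+(-1)^{NT}$. This proves the second claim.

For the first claim, note that $Y=\Psi IF$ is bounded in $L^2$. This follows
from $Q\le R+2S^{-1}\sum\ol t_i\varrho_i$, Lemma~\ref{le:bead} and
\eqref{eq:lln}. So the first two factors can be dropped. Let $Y_k$ be
obtained from $Y$ by replacing the first $k$ beads by single edges. For
fixed $\q$ and $k$ these beads vanish in our units as $N\to\infty$. Hence
$Y-Y_k\to0$ in probability, where we use \eqref{eq:density} for the factor
$I$, and therefore in $L^1$. By independence,
\[
\big|\E[(-1)^{NT}Y_k]\big|\le\big|\E[(-1)^{Nm}]\big|^k\,\E|Y_k| .
\]
The integer $Nm$ takes both parities with positive probability, so we
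conclude by letting $k\to\infty$.
\end{proof}

\begin{lemma}\label{le:central}
We have $J(1-\chi)=O(\delta^{3/2})$.
\end{lemma}

\begin{proof}
We expand the sum in Lemma~\ref{le:transfer} with $F=1$, using
$I=1-\sum_i\one\{l_i\ge S-l_i\}$.

\textbf{Step 1.} Let $e=(1,1)\Lambda(N)/N$, and let
$\mathcal AG(z)=\E[G(z+(l,m)-e)-G(z)]$ for $G$ on the plane. Then
$\E[\Psi(S,T)]=(1+\mathcal A)^n\Psi(\tau,\tau)$. By \eqref{eq:centred} and
Taylor's formula,
$\|n\mathcal AG\|_{C^j}\le(C\delta+o_N(1))\|G\|_{C^{j+2}}$. Since
$1+\mathcal A$ is a Markov operator, we get
$(1+\mathcal A)^n\Psi=\Psi+n\mathcal A\Psi+O(\delta^2)$. That is, up to
$O(\delta^2)$, the expectation $\E[\Psi(S,T)]$ equals
\[
\Psi(\tau,\tau)+\tau\,\nu\big[\Psi(\tau+l,\tau+m)-\Psi(\tau,\tau)
-\phi(t)(l\partial_1+m\partial_2)\Psi(\tau,\tau)\big].
\]

\textbf{Step 2.} Consider the function
$(S',T')\mapsto\nu[\Psi(S'+l,T'+m);\,l\ge S']$. Only beads with $l\ge1/4$
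contribute to it. By \eqref{eq:density}, it is bounded by $C\delta$ and is
$C\delta$-Lipschitz up to $o_N(1)$. Condition on all beads but the first and
use \eqref{eq:lln}. We obtain
\[
n\,\E[\Psi(S,T);\ l_1\ge S-l_1]
=\tau\,\nu[\Psi(\tau+l,\tau+m);\ l\ge\tau]+O(\delta^{3/2}).
\]

\textbf{Step 3.} As $N\to\infty$, the sum $\sum'n^{-1}$ becomes an integral
against $d\tau/\tau$, and $\int\Psi(\tau,\tau)\,d\tau/\tau=J(1)+o_N(1)$. By
\eqref{eq:nu} and Lemma~\ref{le:w},
$J(\chi)=J(1)+2\delta\,\Delta+O(\delta^{3/2})$, where
\begin{multline*}
\Delta=\int d\tau\iint\frac{dl\,dm}{t^3}\Big\{
\Psi_0(\tau+l,\tau+m)\one_{l<\tau}-\Psi_0(\tau,\tau)\\
-\phi(t)(l\partial_1+m\partial_2)\Psi_0(\tau,\tau)\Big\}.
\end{multline*}
The integral converges absolutely, and the integrand vanishes unless
$\tau\in[1/4,1]$. Restrict it to $t>\eta$. By the symmetry between $l$ and
$m$, the last term becomes a total derivative in $\tau$ and integrates to
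zero. Put $S=\tau+l$ in the first term and $S=\tau$ in the second, and
rescale $(l,m)$ by $S$. This gives
\[
\Delta=\lim_{\eta\to0}\int\frac{\psi(S)}{S^2}\,dS\iint_{t>\eta/S}
\Big(\frac{\one_{l<1/2}}{(1-l+m)^3}-1\Big)\frac{dl\,dm}{t^3},
\]
which is $0$ by Lemma~\ref{le:int1}.
\end{proof}

\subsection{Beads are close to cycles}\label{se:cycle}

A bead with a third marked vertex $x$ is electrically equivalent to a star.
Its legs towards $x_-$, $x_+$ and $x$ have resistances $r/2+v(x)$,
$r/2-v(x)$ and $\lambda(x)$, where
\[
v(x)=\frac{\CR(x_-,x)-\CR(x_+,x)}2,\qquad
\lambda(x)=\frac{\CR(x_-,x)+\CR(x_+,x)-r}2 .
\]
Define
\[
\sA=\int\lambda(x)\,dx,\quad\sD=\iint\CR(x,y)\,dx\,dy,\quad
\sE=\int v(x)^2dx,\quad\sF=\int v(x)\,dx .
\]
For $l\le1$ we have
\begin{equation}\label{eq:func}
\sA\le\ol t\varrho,\qquad\sD\le2l\,\ol t\varrho,\qquad
\sE\le lr^2/4,\qquad|\sF|\le lr/2 .
\end{equation}
For a cycle of unit resistance per unit length, with arcs $l$ and $m$, these
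quantities take the \emph{cycle values}
\[
r=\frac{lm}t,\quad\sA=\frac{l^3}{6t},\quad
\sD=\frac{l^3}3-\frac{l^4}{6t},\quad\sE=\frac{lr^2}{12},\quad\sF=0 .
\]

\begin{lemma}\label{le:cycle}
Fix $a\in(0,1)$ and restrict $\delta^{-1}\nu$ to $\{l\le1,\ a\le t\le1/a\}$.
As $\delta\to0$, the law of $(l,m)$ converges to $2t^{-3}dl\,dm$, and the
differences between $r,\sA,\sD,\sE,\sF$ and their cycle values converge to
$0$ in measure.
\end{lemma}

\begin{proof}
The first claim is \eqref{eq:nu}. For a blob of perimeter $S$, let $D$ be the
average of $|\CR(x,y)-d(S-d)/S|$ over all pairs of boundary vertices, where
$d$ is their distance along the boundary. We claim that $J(D\wedge1)=o(1)$.

By Lemmas~\ref{le:transfer} and~\ref{le:central}, it suffices to show that
$D\to0$ in probability on $\{1/2\le S\le1\}$ for a necklace of independent
beads. By \eqref{eq:centred}, Lemma~\ref{le:bead} and Doob's inequality, the
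partial sums of $r_i-l_i$ tend to $0$ uniformly, in probability. The
resistance between two junctions of the necklace is $R_1(R-R_1)/R$, where
$R_1$ is the sum of the $r_i$ between them. So the claim holds for pairs of
junctions. Replacing each vertex by the first vertex of its bead changes the
average by at most $C\sum_i\ol t_i(\ol t_i+\varrho_i)$. This has mean
$O(\delta)$ by Lemma~\ref{le:bead}.

By \eqref{eq:slow}, we can apply the claim at finitely many scales $xN$,
chosen so that the windows on which $\psi>0$ cover $[a,1/a]$. The marked
vertices of a bead form a uniform pair, and the five quantities are
continuous functions of resistances between boundary vertices, integrated
over the outer arc. The lemma follows.
\end{proof}

By \eqref{eq:func} and Lemma~\ref{le:bead}, the variables
$r^2,\sA,\sD,\sE,\sF^2$ are uniformly integrable under these restricted
measures.

\subsection{Averaging over the order of the beads}\label{se:order}

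\begin{lemma}\label{le:order}
Given $n$ beads, let $\ol Q$ be the mean of $Q$ when they are arranged into a
necklace in uniformly random order. Then
\[
\ol Q=\frac R6+\frac1{S^2}\Big(\sum_i\Phi_i+\frac{\mathcal E}R\Big),
\]
where $\Phi_i$ is the value at the $i$th bead of
\[
\Phi=2(S-l)\sA+\frac{(S-l)lr}3+\sD-\frac{l^2R}6
+\frac1R\Big(2\sF^2-2S\sE-\frac{S(S-l)r^2}6\Big),
\]
and
\[
\mathcal E=\sum_{i\ne j}
\Big(2\sF_i\sF_j-\frac{l_ir_il_jr_j}6+\frac{l_i^2r_j^2}6\Big).
\]
\end{lemma}

\begin{proof}
Suppose first that $x$ and $y$ lie in the same bead $\Fb_i$. The rest of the
necklace is a resistor $R-r_i$ between its two marked vertices. This lowers
the resistance between $x$ and $y$ by $(v(x)-v(y))^2/R$. The total
contribution of such pairs to $S^2Q$ is $\sD_i-2(l_i\sE_i-\sF_i^2)/R$.

Now let $x\in\Fb_i$ and $y\in\Fb_j$ with $i\ne j$. Replacing the two beads by
stars gives
\[
\CR(x,y)=\lambda(x)+\lambda(y)+\frac{R_1(R-R_1)}R,\qquad
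R_1=\frac{r_i+r_j}2-v(x)+v(y)+R_2 ,
\]
where $R_2$ is the sum of $r_k$ over the beads which come after $\Fb_i$ and
before $\Fb_j$. Each other bead is among these with probability $1/2$. For
two other beads, the first is among these and the second is not with
probability $1/6$. Hence the mean of $R_1(R-R_1)$ is
\[
\frac{R^2}6+\frac{R(r_i+r_j)}6+\frac{(r_i-r_j)^2}{12}
-\frac16\sum_kr_k^2-(v(x)-v(y))^2 .
\]
Integrate over $x$ and $y$, sum over $i\ne j$, and collect the terms which
involve only one bead.
\end{proof}

We will need the value of this formula when one bead is a cycle with arcs
$l$ and $m$, and the others are infinitesimal edges of total length $\tau$.
Then $S=\tau+l$, $R=\tau+r$, and the necklace is a cycle of length $S$ with
a chord of length $m$. Without the chord, $Q=S/6$. Adding the chord lowers
$\CR(x,y)$ by $(f(x)-f(y))^2/(m+l\tau/S)$, where $f$ is the potential of a
unit current between the endpoints of the chord in the cycle. At a uniform
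point, $f$ is uniform in an interval of length $l\tau/S$. Therefore, at the
cycle values,
\begin{equation}\label{eq:theta}
\frac{r-l}6+\frac\Phi{S^2}=-\frac{l^2\tau^2}{6S(mS+l\tau)}
=:X_\Theta(\tau,l,m).
\end{equation}

\subsection{Proof of the expansion}\label{se:odeproof}

\begin{proof}[Proof of Proposition~\ref{pr:ode}]
We prove \eqref{eq:goal}. By H\"older's inequality, \eqref{eq:X4} and
Lemma~\ref{le:central},
\[
|J((1-\chi)X)|\le J(1-\chi)^{3/4}J(X^4)^{1/4}=O(\delta^{9/8}).
\]
By Lemma~\ref{le:transfer}, it remains to expand $\E[\Psi IX]$. The weight
$\Psi I$ is symmetric in the beads, so Lemma~\ref{le:order} allows us to
replace $X$ by
\[
\frac{R-S}6+\frac1{S^2}\Big(\sum_i\Phi_i+\frac{\mathcal E}R\Big).
\]
Recall that $1/2\le S\le1$ when $\Psi\ne0$. The terms containing $1/R$ add up
to at most $CR$ in absolute value. By \eqref{eq:lower}, we can replace $1/R$
by $1/(R\vee\frac1{20})$ in all of them, at a cost of $o(\delta)$. The
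estimates below are uniform in $\tau\in[1/8,2]$.

\textbf{Step 1. Pairs of beads.} By \eqref{eq:func}, independence and
Lemma~\ref{le:bead}, the term $\mathcal E$ contributes at most
$C\nu[(\ol t+\varrho)^2;l\le1]^2=O(\delta^2)$.

\textbf{Step 2. The linear term.} Let $S',T',R'$ be the sums over the beads
$\Fb_2,\dots,\Fb_n$, and define
\[
Y(l,m)=\E\Big[\Psi(S'+l,T'+m);\ l<S',\ \max_{i\ge2}l_i<(S'+l)/2\Big].
\]
By symmetry, and because $\nu[(r-l)\phi(t)]=0$,
\[
\E[\Psi I(R-S)]=\tau\,\nu\big[(r-l)\big(Y(l,m)-\phi(t)Y(0,0)\big)\big].
\]
The function $\Psi$ is Lipschitz. For $t\le1/8$, the events in $Y(l,m)$ and
$Y(0,0)$ differ, on the support of $\Psi$, only if some $l_i\ge1/8$ lies in
$[S'-l_i,S'-l_i+l)$. By \eqref{eq:density}, this has probability at most
$C\delta l$. Hence
\[
|Y(l,m)-\phi(t)Y(0,0)|\le C\,\ol t\,\one_{l\le1}.
\]
By Lemma~\ref{le:bead}, the beads with $t\notin(a,1/a)$ therefore contribute
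at most $C\delta a^{1/4}+o_N(1)$. By \eqref{eq:lln}, $Y(l,m)$ converges to
$\Psi_0(\tau+l,\tau+m)\one_{l<\tau}$ as $\delta\to0$, uniformly away from
$l=\tau$. Applying Lemma~\ref{le:cycle} and letting $a\to0$, we find that
$\delta^{-1}\E[\Psi I(R-S)]$ converges to
\[
2\tau\iint\frac{dl\,dm}{t^3}\,(r-l)
\Big\{\Psi_0(\tau+l,\tau+m)\one_{l<\tau}-\phi(t)\Psi_0(\tau,\tau)\Big\},
\]
where $r$ takes its cycle value, so that $r-l=-l^2/t$.

\textbf{Step 3. Single beads.} We have
$\E[\Psi IS^{-2}\sum_i\Phi_i]=n\,\E[\Psi IS^{-2}\Phi_1]$. On the support of
$\Psi$, \eqref{eq:func} gives
$|\Phi_1|\le C(\ol t_1+\varrho_1)^2(1+R')$. By Lemma~\ref{le:bead} and
\eqref{eq:lln}, the beads with $t_1\notin(a,1/a)$ again contribute at most
$C\delta a^{1/4}+o_N(1)$. As $\delta\to0$, the vector $(S',T',R')$ converges
in probability to $(\tau,\tau,\tau)$, and $R'$ is bounded in $L^2$ on
$\{S'\le1\}$. By Lemma~\ref{le:cycle},
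$\delta^{-1}\E[\Psi IS^{-2}\sum_i\Phi_i]$ converges to
\[
2\tau\iint\frac{dl\,dm}{t^3}\,\Psi_0(\tau+l,\tau+m)\,\one_{l<\tau}\,
\frac{\Phi}{(\tau+l)^2},
\]
where $\Phi$ is evaluated at the cycle values with $S=\tau+l$ and
$R=\tau+r$.

\textbf{Step 4. Conclusion.} We add the limits, use \eqref{eq:theta}, and
integrate against $d\tau/\tau$. Then $\delta^{-1}J(X)$ converges to
\[
2\int d\tau\iint\frac{dl\,dm}{t^3}\Big\{
\Psi_0(\tau+l,\tau+m)\one_{l<\tau}X_\Theta(\tau,l,m)
+\phi(t)\Psi_0(\tau,\tau)\frac{l^2}{6t}\Big\}.
\]
As in the proof of Lemma~\ref{le:central}, we restrict to $t>\eta$, put
$S=\tau+l$ in the first term and $S=\tau$ in the second, and rescale $(l,m)$
by $S$. The limit becomes
\[
\frac13\int\psi(S)\frac{dS}S\ \lim_{\eta\to0}
\Big(\frac13\int_\eta^\infty\phi(St)\frac{dt}t-\mathcal I(\eta)\Big),
\]
where $\mathcal I$ is the integral in Lemma~\ref{le:int2}. For small $\eta$,
\[
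\int_\eta^\infty\phi(St)\frac{dt}t
=\log\frac1\eta-\log S+\int\psi(x)\log x\,\frac{dx}x .
\]
The last two terms cancel when we integrate against $\psi(S)\,dS/S$. By
Lemma~\ref{le:int2}, the limit is $-\sB/3$.
\end{proof}

\begin{remark}
The following check is not used in the proof. If we carry out the same
computation formally for the graph distance, then $1/6$ becomes $1/4$, the
cycle value of $r$ is $l\wedge m$, and $X_\Theta(1-l,l,m)$ becomes
$-(l-m)_+(1-2m)(1-t)/4$. The integral in Step~4 is then $0$. So $M$ has
exponent $\delta/2$ to second order, and distances have exponent
$s(1-\delta/2)=1/2$, in agreement with \cite{LGM}.
\end{remark}

\section{Proof of the main results}\label{se:proof}

In this section we return to the original units and pass from the function
$M$ to the map with fixed perimeter. We first record a standard local bound.

\begin{lemma}\label{le:local}
For all $L,j\ge1$ we have $\p[\Xi_L=j]\le C_\q Lj^{-1-s}$.
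\end{lemma}

\begin{proof}
Fix a large $a$. For $j\le aL^{1/s}$, the bound follows from the local limit
theorem \cite[Theorem~8.4.1]{BGT}, with some constant $K$ which we may
increase. For larger $j$ we use induction on $L$. By symmetry of the
summands,
\[
j\,\p[\Xi_L=j]=L\sum_ii\,\p[\xi=i]\,\p[\Xi_{L-1}=j-i]
\le C_\q Lj^{-s}\big(1+KLj^{-s}\big),
\]
where we split the sum at $i=j/2$. Since $Lj^{-s}\le a^{-s}$, the right side
is at most $KLj^{-s}$ when $a$ and then $K$ are large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\eta_*=\delta/3-2\sB\delta^2/3$. By integrating
Proposition~\ref{pr:ode}, we obtain
\begin{equation}\label{eq:Mexp}
\frac{\log M(N)}{\log N}=\eta_*+o(\delta^2).
\end{equation}
Decompose the map as in \eqref{eq:gf}, so that $\CR_\ell=r_1+\dots+r_n$. Let
$L=t_1+\dots+t_n$. The law of $(n,\Fb_1,\dots,\Fb_n)$ has density
\[
\frac{\CW_c^2\,\p[\Xi_{L+2}=2\ell-L\mid L]}
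{(2\ell+1)W^{(\ell)}c_\q^{-\ell}}
\]
with respect to counting measure for $n$ and independent beads. It vanishes
for $n>\ell$.

Let $N=\ell^s$ and $N_1=N\log^2\ell$. For $L>N_1$, the density is smaller
than any power of $\ell$, by \eqref{eq:xi} and Markov's inequality applied
to $e^{-\Xi_{L+2}/\ell}$. For $L\le N_1$, Lemma~\ref{le:local} bounds it by
$C_\q\ell^{s-1}\log^2\ell=C_\q N^{\delta-1}\log^2\ell$. Thus an event has
vanishing probability if, for independent beads,
\[
N^{\delta-1}\log^2\ell\sum_{n\le\ell}\p[\text{the event occurs and }L\le N_1]
\to0 .
\]

Fix a small $\gamma>0$. This criterion applies directly to
$\{n<N^{1-\delta-\gamma}\}$. It also applies to $\{n>N^{1-\delta+\gamma}\}$,
since for such $n$ all $t_i$ are at most $N_1$ with probability at most
$\exp(-N^{\gamma/2})$. For $n$ between these values, it suffices to show
that an event has probability at most $C_\q N^{-2\gamma}$.

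On $\{L\le N_1\}$ we have $\CR_\ell=\sum r_i\phi(t_i/(2N_1))$. By Markov's
inequality, this exceeds $N^{2\gamma}nM(2N_1)$ with probability at most
$N^{-2\gamma}$. For the lower bound, let $N_2=N^{1-6\gamma}$. Then
$\CR_\ell\ge\sum r_i\phi(t_i/N_2)$. This sum has mean $nM(N_2)$, and by
Lemma~\ref{le:bead} its variance is at most
$Cn\Lambda(N_2)\theta_{N_2}^2N_2$. So it is less than half of its mean with
probability at most $CN_2/(n\Lambda(N_2))\le C_\q N^{-2\gamma}$.

By \eqref{eq:Mexp}, with probability tending to $1$ the ratio
$\log\CR_\ell/\log\ell$ is within $C\gamma+o(\delta^2)$ of
$s(1-\delta+\eta_*)$. We take $\gamma=\delta^3$. Since $s\delta=2\eps$ and
$s\delta^2=8\eps^2+O(\eps^3)$,
\[
s(1-\delta+\eta_*)=\frac12-\frac\eps3-\frac{16}3\,\sB\,\eps^2+O(\eps^3).
\]
Finally, $16\sB/3=\Fa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:alg}]
Suppose that such a polynomial $P$ exists. It must depend on its second
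variable. By the Newton--Puiseux theorem, for small $\eps>0$ the roots of
$P(1+\eps,\cdot)$ are given by finitely many convergent Puiseux series in
$\eps$ with algebraic coefficients. One of these series takes the value
$\rho_j$ at $\eps=\alpha_j-1$ for infinitely many $j$. By
Theorem~\ref{th:main}, its coefficient of $\eps^2$ is $-\Fa$. This is
impossible because $\pi$ is transcendental.
\end{proof}

\appendix

\section{Two integrals}\label{app}

Here $l,m>0$ and $t=l+m$, and $o(1)$ refers to the limit $\eta\searrow0$.

\begin{lemma}\label{le:int1}
We have
\[
\iint_{t>\eta}\Big(\frac{\one_{l<1/2}}{(1-l+m)^3}-1\Big)\frac{dl\,dm}{t^3}
=o(1).
\]
\end{lemma}

\begin{proof}
The second term integrates to $1/\eta$. In the first, use the variables $t$
and $v=1-l+m$. Then $dl\,dm=dt\,dv/2$, and the domain is
$t\vee(1-t)<v<1+t$. Integrating over $v$ leaves
\[
\frac14\left(\int_\eta^{1/2}\frac{dt}{t^3(1-t)^2}
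+\int_{1/2}^\infty\frac{dt}{t^5}
-\int_\eta^\infty\frac{dt}{t^3(1+t)^2}\right).
\]
By partial fractions, the three integrals are, up to $o(1)$,
\[
\frac1{2\eta^2}+\frac2\eta+3\log\frac1\eta-5,\qquad4,\qquad
\frac1{2\eta^2}-\frac2\eta+3\log\frac1\eta-1 .
\]
The total is $1/\eta+o(1)$.
\end{proof}

\begin{lemma}\label{le:int2}
We have
\[
\mathcal I(\eta):=\iint_{t>\eta,\ l<1/2}
\frac{l^2(1-l)^2\,dl\,dm}{(m+l(1-l))\,t^3\,(1-l+m)^3}
=\frac13\log\frac1\eta+\sB+o(1).
\]
\end{lemma}

\begin{proof}
Let $p=m/t$, $q=m/(1-l+m)$ and $D=p+q-2pq$. Then
\begin{gather*}
t=\frac qD,\qquad1-l+m=\frac pD,\qquad dl\,dm=\frac{pq}{D^3}\,dp\,dq,\\
l(1-l)=\frac{pq(1-p)(1-q)}{D^2},\qquad m+l(1-l)=\frac{pq(1-pq)}{D^2}.
\end{gather*}
The integrand becomes
\[
\frac{(1-p)^2(1-q)^2}{1-pq}\Big(\frac{1-p}p+\frac{1-q}q\Big)\,dp\,dq
\qquad\text{on }\{\eta D<q<p<1\}.
\]
By symmetry, we can keep only the term $(1-q)/q$ and integrate it over
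$\{p\wedge q>\eta D\}$. Up to $o(1)$, this domain can be replaced by
$\{q>\eta p\}$. Now write
\[
\frac1{q(1-pq)}=\frac1q+\frac p{1-pq}.
\]
The first part contributes
\[
\int_0^1(1-p)^2\Big(\log\frac1{\eta p}-\frac{11}6\Big)dp+o(1)
=\frac13\log\frac1\eta+o(1).
\]
Expanding the geometric series, we see that the second part converges to
\[
\int_0^1\!\!\int_0^1\frac{p(1-p)^2(1-q)^3}{1-pq}\,dp\,dq
=\sum_{k\ge1}\frac{12}{k(k+1)^2(k+2)^2(k+3)^2}.
\]
The summand equals
\[
\frac1{3k}+\frac6{k+1}-\frac3{k+2}-\frac{10}{3(k+3)}
-\frac3{(k+1)^2}-\frac6{(k+2)^2}-\frac1{(k+3)^2},
\]
and the sum is $593/36-10\cdot\pi^2/6=\sB$.
\end{proof}

\end{document}
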